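\documentclass[12pt,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\f}[2]{\frac{#1}{#2}}
\newcommand{\Lul}[1]{L^{#1}_{ul}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cd}{\mathcal D}
\newcommand{\cl}{\mathcal L}

\begin{document}

\title[Global regularity for the 2D Kuramoto-Sivashinsky equation]
{The Kuramoto-Sivashinsky equation in two dimensions: global regularity and
estimates independent of the size of the domain}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the two dimensional Kuramoto-Sivashinsky (KS) equation is globally
well-posed for arbitrarily large data, on every periodic rectangle and in the plane.
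The solutions are smooth for positive times, and the long-time average of
$|\nabla\phi|^2$ per unit area is bounded by an absolute constant. In the periodic
case we also obtain an absorbing ball, with radius an explicit power of the period,
and a finite dimensional global attractor. All of these results come from one new
{\it a priori} estimate: a suitably penalized maximum of $\De\phi-\phi$ grows at most
linearly in time, at a universal rate.
\end{abstract}

\maketitle

\section{Introduction}

The Kuramoto-Sivashinsky equation in two space dimensions
\begin{equation}
\label{KS}
\left\{\begin{array}{l}
\phi_t+\De^2\phi+\De\phi+\f12|\nabla\phi|^2=0,\qquad x\in\R^2,\\
\phi(0,x)=\phi_0(x)
\end{array}\right.
\end{equation}
describes the height of a weakly unstable flame front \cite{Siv} and the phase of a
field of chemical oscillators \cite{KT}. We consider real-valued solutions, both in
the whole plane and with period cell $\Om=[-L_1,L_1]\times[-L_2,L_2]$. In the
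periodic case we put $L=\max(1,L_1,L_2)$ and write $\bar\phi(t)$ for the mean of
$\phi(t,\cdot)$ over $\Om$. A large cell carries many linearly growing modes, and the
basic question is whether the nonlinearity keeps them under control.

In one dimension the answer has long been known. The nonlinear term drops out of the
energy identity for $u=\phi_x$, which gives global existence \cite{Tad}. Absorbing
balls were constructed and successively improved in \cite{NST,CEES,GO,BG}, and time
averages were estimated in \cite{Otto,GJO}. The recent paper \cite{IKX} proves that
$\limsup_{t\to\infty}\|u(t)\|_{L^2}\le CL^{5/6}$.

In two dimensions this cancellation is lost, since the energy identity for
$\nabla\phi$ contains the term $\f12\int|\nabla\phi|^2\De\phi$. There is no maximum
principle either. Global solutions have been constructed in thin or strongly
anisotropic domains, under restrictions on the data \cite{ST,Mol,BKRZ,KM}, and for
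small data when there is at most one growing mode in each direction
\cite{AM19,AM21}. They are also known for several modifications of the equation
\cite{LY,FM,ELW,TM}. For \eqref{KS} itself, global regularity has remained open in
both the periodic setting and the plane; see \cite{AMM,TM} for recent accounts.
(Boundary value problems, for which see \cite{Pok,LT}, are a separate subject.)

Conditions that rule out blow-up are given in \cite{BBT,SS,LRY}. Our starting point
is the criterion of Stanislavova and Stefanov \cite[Theorem 3]{SS}: a periodic
solution stays classical as long as either $\|\phi(t)\|_{L^2}$ or
$\int_0^t\|\nabla\phi\|_{L^2}^2\,ds$ stays finite. We show that both quantities grow
at most linearly in time.

To treat the periodic problem and the Cauchy problem together, we use the uniformly
local norms
$$
\|f\|_{\Lul p}=\sup_{x\in\R^2}\|f\|_{L^p(x+Q)},\qquad Q=[0,1]^2 .
$$
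The space $\Lul2$ contains $L^2(\R^2)$, $L^\infty(\R^2)$ and all periodic, locally
square integrable functions. By a solution we mean a mild solution, as defined in
Section \ref{sec:local}. Our main result is the following.

\begin{theorem}
\label{theo:1}
For every $\phi_0\in\Lul2$, the KS equation \eqref{KS} has a unique solution, defined
for all $t\ge0$. It is $C^\infty$ for $t>0$, and each of its derivatives is bounded
on $[\delta,T]\times\R^2$ whenever $0<\delta<T<\infty$. There is an absolute constant
$C$ such that, for all $t\geq 0$,
\begin{equation}
\label{main}
\|\phi(t)\|_{\Lul2}+\sup_{x\in\R^2}\int_0^t\int_{x+Q}|\nabla\phi|^2\,dy\,ds
\le C\big(1+t+\|\phi_0\|_{\Lul2}^4\big).
\end{equation}
If $\phi_0$ is periodic with cell $\Om$, then so is $\phi$, and
$\phi\in C([0,\infty);L^2(\Om))$. If $\phi_0\in L^2(\R^2)$, then
$\phi\in C([0,\infty);L^2(\R^2))$.
\end{theorem}

{\bf Remarks:}
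\begin{itemize}
\item There is no assumption on the size or symmetry of the data, or on $L_1,L_2$.
\item By differentiation and a Galilean transformation, the theorem gives global
smooth solutions of the vector form $u_t+\De^2u+\De u+(u\cdot\nabla)u=0$ for all
smooth periodic curl-free data. By even reflection, it covers rectangles with the
boundary conditions $\p_n\phi=\p_n\De\phi=0$.
\item The proof does not extend as it stands to three dimensions, and we make no
claim there. The obstruction is identified after Proposition \ref{prop:1}.
\end{itemize}

Since the constant in \eqref{main} does not depend on $\Om$, we get a bound on the
energy density that is uniform in the size of the system.

\begin{corollary}
\label{cor:1}
There is an absolute constant $C$ such that every periodic solution of \eqref{KS}
satisfies
\begin{equation}
\label{extensive}
\limsup_{T\to\infty}\f1{T|\Om|}\int_0^T\int_\Om|\nabla\phi|^2\,dx\,dt\le C .
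\end{equation}
\end{corollary}

This is the scaling with system size seen in simulations, see \cite{KKP}. Integrating
\eqref{KS} over $\Om$ gives
\begin{equation}
\label{mean}
-\f{d}{dt}\bar\phi=\f1{2|\Om|}\int_\Om|\nabla\phi|^2\,dx,
\end{equation}
so \eqref{extensive} also says that the mean speed of the flame front has a universal
bound.

Next, we show that the periodic problem is dissipative once the drift of the mean is
removed. The estimate does not involve the initial data at all.

\begin{theorem}
\label{theo:2}
There is an absolute constant $C$ such that every periodic solution of \eqref{KS}
satisfies
\begin{equation}
\label{absorb}
\|\phi(t)-\bar\phi(t)\|_{\Lul2}\le C\Big(L+\f{L^2}{t}\Big),\qquad t>0 .
\end{equation}
In particular, $\|\phi(t)-\bar\phi(t)\|_{L^2(\Om)}\le CL|\Om|^{1/2}$ for $t\ge L$.
\end{theorem}

\begin{corollary}
\label{cor:2}
For every integer $k\ge1$ there is $C_k$ such that every periodic solution satisfies
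\begin{equation}
\label{higher}
\sup_{t\ge2L}\|D^k\phi(t)\|_{L^\infty}\le C_kL^{k+2}.
\end{equation}
The semiflow $\phi_0\mapsto\phi(t)-\bar\phi(t)$ on the mean zero functions in
$L^2(\Om)$ has a compact global attractor of finite fractal dimension.
\end{corollary}

We do not expect the powers of $L$ in \eqref{higher} to be sharp.

We now describe the idea of the proof. If the linear terms are deleted from
\eqref{KS}, a smooth solution satisfies
$$
(\p_t+\nabla\phi\cdot\nabla)(\De\phi-\phi)=-|D^2\phi|^2-\tfrac12|\nabla\phi|^2,
$$
so that $\max(\De\phi-\phi)$ decreases. This is a form of the classical one-sided
estimate of Oleinik and Kruzhkov, and the bilaplacian destroys it. We replace the
maximum by the penalized maximum
\begin{equation}
\label{Lambda}
\La[\phi]=\max\Big\{\int_\Om(\De\phi-\phi)\rho\,dx-2\int_\Om\f{(\De\rho)^2}{\rho}\,dx\Big\},
\end{equation}
taken over smooth periodic $\rho>0$ with $\int_\Om\rho=1$. With the coefficient $2$ in
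front of the penalty, the indefinite terms produced by $\De^2\phi$ and by
$\f12|\nabla\phi|^2$ cancel exactly. In two dimensions, what remains of $\La'$ is
minus a sum of squares, plus one term of lower order. This leads to $\La'\le C$.
Taking $\rho$ constant shows that $\La\ge-\bar\phi$, and then \eqref{mean} bounds
$\int_0^t\|\nabla\phi\|_{L^2}^2\,ds$, as the criterion of \cite{SS} requires. To get
constants independent of $\Om$ we use a localized version of this last step.

To our knowledge, the use of \eqref{Lambda} and the identity for its derivative are
new. Several surrounding ideas are not. Differentiating a ground state quantity along
a flow to obtain a sum of squares is the method of Perelman's $\lambda$-functional
\cite{Per}. Integrating a Hamilton-Jacobi equation against a dual density is close to
the adjoint method of Evans \cite{Ev}. The view that KS behaves at large scales like
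an entropy solution of Burgers' equation comes from Giacomelli and Otto \cite{GO}. The
Euler-Lagrange system for \eqref{Lambda} describes the fold of an Ambrosetti-Prodi
problem \cite{AP}. The bounds \eqref{W1} below belong to a known family of
inequalities for positive densities \cite{JM,Vil}, and the test function argument
for \eqref{U} is like the one used for steady states in \cite{CT}. We give proofs of
all these ingredients in the form needed here.

\section{Preliminaries}

The letters $c,C$ denote positive absolute constants, unless stated otherwise. In
particular they do not depend on $\Om$. Periodic functions are regarded as functions
on $\R^2$, and all convolutions are over $\R^2$. We write $D^kf$ for the array of
derivatives of order $k$, and $|\cdot|$ for the Euclidean norm of an array.

\subsection{Uniformly local spaces and the local theory}
\label{sec:local}

Splitting a kernel $K$ over unit squares and applying Young's inequality to each
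piece gives, as in \cite{MT},
\begin{equation}
\label{young}
\|K*f\|_{\Lul r}\le C\|f\|_{\Lul p}\sum_{n\in\Z^2}\|K\|_{L^m(n+Q)},
\qquad 1+\f1r=\f1m+\f1p .
\end{equation}
The kernel of $S(t)=e^{-t(\De^2+\De)}$ is $t^{-1/2}K_t(t^{-1/4}x)$, where
$\widehat K_t(\xi)=e^{-|\xi|^4+\sqrt t|\xi|^2}$. For $0<t\le1$ the functions $K_t$
form a bounded set in the Schwartz class. Hence
\begin{equation}
\label{semigroup}
\|D^jS(t)f\|_{\Lul r}\le C_j\,t^{-\f j4-\f12(\f1p-\f1r)}\|f\|_{\Lul p},
\qquad 1\le p\le r\le\infty,\quad 0<t\le1 .
\end{equation}
The same holds for the usual $L^p(\R^2)$ norms, and also for $0<t\le T$ with a
constant depending on $T$.

A {\it solution} of \eqref{KS} on $[0,T]$ is a function $\phi$ such that
$$
\|\phi\|_{X_T}=\sup_{0<t\le T}\Big(\|\phi(t)\|_{\Lul2}+t^{3/8}\|\nabla\phi(t)\|_{\Lul4}\Big)<\infty
$$
and
\begin{equation}
\label{duhamel}
\phi(t)=S(t)\phi_0-\f12\int_0^tS(t-s)|\nabla\phi(s)|^2\,ds .
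\end{equation}
The following lemma is of a standard type. We include the proof because we need its
constants to be independent of the period.

\begin{lemma}
\label{le:local}
Let $M\ge1$, $\|\phi_0\|_{\Lul2}\le M$ and $T=cM^{-4}$, where $c\in(0,1)$ is a small
absolute constant. Then \eqref{KS} has a solution on $[0,T]$ with
$\|\phi\|_{X_T}\le CM$. It is smooth for $t>0$, and
\begin{equation}
\label{smoothing}
\|D^k\phi(t)\|_{L^\infty}\le C_kMt^{-(k+1)/4},\qquad k\ge0,\quad 0<t\le T .
\end{equation}
Two such solutions satisfy $\|\phi-\psi\|_{X_T}\le C\|\phi_0-\psi_0\|_{\Lul2}$.
Solutions are unique on any time interval. Periodic data give a periodic solution in
$C([0,T];L^2(\Om))$, and data in $L^2(\R^2)$ give a solution in $C([0,T];L^2(\R^2))$.
\end{lemma}

\begin{proof}
We have $\|\nabla\phi\cdot\nabla\psi(s)\|_{\Lul2}\le s^{-3/4}\|\phi\|_{X_T}\|\psi\|_{X_T}$.
By \eqref{semigroup}, $\|S(\cdot)\phi_0\|_{X_T}\le CM$ and
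$$
\Big\|\int_0^tS(t-s)\nabla\phi\cdot\nabla\psi\,ds\Big\|_{X_T}
\le CT^{1/4}\|\phi\|_{X_T}\|\psi\|_{X_T}.
$$
The contraction principle gives existence and Lipschitz dependence. The same
inequality, applied on successive short intervals, gives uniqueness, and therefore
the preservation of periodicity.

For $k=0,1$, the $L^\infty$ norm of $D^k$ applied to the integral in \eqref{duhamel}
is at most
$$
CM^2\int_0^t(t-s)^{-(k+1)/4}s^{-3/4}\,ds=CM^2t^{-k/4}.
$$
Since $Mt^{1/4}\le1$, \eqref{smoothing} follows for these $k$. Suppose it holds up to
order $k\ge1$. Then $\|D^{k-1}|\nabla\phi(s)|^2\|_{L^\infty}\le C_kM^2s^{-(k+3)/4}$,
and Duhamel's formula on $[t/2,t]$ gives
$$
\|D^{k+1}\phi(t)\|_{L^\infty}\le C_kMt^{-(k+2)/4}
+C_kM^2t^{-(k+3)/4}\int_{t/2}^t(t-s)^{-1/2}\,ds\le C_kMt^{-(k+2)/4}.
$$
This proves \eqref{smoothing}. Smoothness in time follows from the equation.

Finally, let $\phi_0\in L^2(\R^2)$. The Picard iterates $\phi^n$ also satisfy
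\eqref{smoothing} with $k=1$. So the numbers
$a_n=\sup_t t^{1/4}\|\nabla\phi^n(t)\|_{L^2(\R^2)}$ obey
$a_{n+1}\le C\|\phi_0\|_{L^2}+CMT^{1/4}a_n$, and they are bounded if $c$ is small.
Hence $|\nabla\phi|^2\in L^1(0,T;L^2(\R^2))$, and \eqref{duhamel} gives continuity in
$L^2(\R^2)$. In the periodic case $|\nabla\phi|^2\in L^1(0,T;L^2(\Om))$ by the
definition of $X_T$, and we conclude in the same way.
\end{proof}

In particular, a solution can be continued as long as its $\Lul2$ norm stays bounded.

\subsection{Two averaging kernels}

Let $\nu(x)=c_0\exp(-2\sqrt{1+|x|^2})$, with $c_0$ chosen so that $\int\nu=1$. Then
$|D^k\nu|\le C_k\nu$. Let $G$ be the kernel of $(1-\De)^{-1}$ on $\R^2$. It is
positive, it has integral one, and it is comparable to $g(x)\log(2+|x|^{-1})$, where
$g(x)=(1+|x|)^{-1/2}e^{-|x|}$. We have
\begin{equation}
\label{kernels}
c\,\nu\le\nu*G\le CG .
\end{equation}
The first inequality follows from $\nu(x-y)\ge e^{-2|y|}\nu(x)$. For the second, the
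part of $G$ in the unit disc contributes at most $C\nu\le Cg$. The rest contributes at
most $C\nu*g$, which is at most $Cg$ because
$g(x-y)\le(1+|y|)^{1/2}e^{|y|}g(x)$. By \eqref{young} and the positivity of $\nu$, we
also have
\begin{equation}
\label{Gmap}
\|G*f\|_{\Lul2}\le\|G*f\|_{\Lul4}\le C\|f\|_{\Lul1},\qquad
\|f\|_{\Lul1}\le C\sup_x(\nu*|f|)(x).
\end{equation}

\subsection{Averages with respect to a positive density}
\label{sec:rho}

Let $\rho>0$ be smooth and periodic, with $\int_\Om\rho=1$. Put
$$
q=\f{\De\rho}{\rho},\qquad b=\f{\nabla\rho}{\rho},\qquad
\av{F}=\int_\Om F\rho\,dx,\qquad \|F\|_\rho=\av{|F|^2}^{1/2}.
$$
For every smooth periodic $F$, integration by parts gives
\begin{equation}
\label{rule}
\av{\De F}=\av{qF},\qquad \av{b\cdot\nabla F}=-\av{qF}.
\end{equation}
In particular $\av q=0$ and $\av{\De q}=\av{q^2}$. We use the abbreviations
$$
I=\av{q^2},\qquad P=\av{|\nabla q|^2},\qquad N=D^2q-\tfrac12(\De q)\,\mathrm{Id}.
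$$
Because the dimension is two,
\begin{equation}
\label{twod}
2|D^2q|^2-(\De q)^2=2|N|^2 .
\end{equation}

\begin{lemma}
\label{le:weights}
With this notation,
\begin{align}
\label{W1}
&\big\||b|^2\big\|_\rho\le2\sqrt I,\qquad \|D^2\rho/\rho\|_\rho\le4\sqrt I,\\
\label{W2}
&I^{3/2}\le2P,\qquad |\av{q\De q}|\le8\sqrt I\,\|N\|_\rho .
\end{align}
\end{lemma}

\begin{proof}
The field $b$ is a gradient and $\operatorname{div}b=q-|b|^2$. So Bochner's formula
reads $\f12\De|b|^2=|Db|^2+b\cdot\nabla(q-|b|^2)$. Averaging it and using
\eqref{rule}, we find
$$
\av{|Db|^2}=I-\tfrac12\av{q|b|^2}.
$$
Since $2|Db|^2\ge(q-|b|^2)^2$, it follows that
$$
\av{|b|^4}\le I+\av{q|b|^2}\le\tfrac32I+\tfrac12\av{|b|^4}.
$$
Thus $\av{|b|^4}\le3I$, and then $\av{|Db|^2}\le2I$. As
$D^2\rho/\rho=Db+b\otimes b$, this proves \eqref{W1}.

Next, by \eqref{rule} and \eqref{W1},
$I^2=\av{b\cdot\nabla q}^2\le\av{|b|^2}P\le2\sqrt I\,P$. Finally,
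$$
\av{q\De q}=\int_\Om\De\rho\,\De q\,dx=\int_\Om D^2\rho:D^2q\,dx
=\int_\Om D^2\rho:N\,dx+\tfrac12\av{q\De q}.
$$
Hence $\av{q\De q}=2\av{(D^2\rho/\rho):N}$, and \eqref{W1} completes the proof.
\end{proof}

\section{The functional $\La$ and its evolution}
\label{sec:Lambda}

The next lemma solves the Euler-Lagrange system for \eqref{Lambda}.

\begin{lemma}
\label{le:EL}
For every smooth periodic $\phi$ there is a unique triple $(q,\rho,\La)$, with
$q,\rho$ smooth and periodic and $\La\in\R$, such that
\begin{equation}
\label{EL}
\De\phi-\phi=4\De q-2q^2+\La,\qquad \De\rho=q\rho,\qquad\rho>0,\qquad\int_\Om\rho\,dx=1 .
\end{equation}
The number $\La$ equals the maximum in \eqref{Lambda}; in particular
$\La\le\max(\De\phi-\phi)$. If $\phi$ is smooth in $(t,x)$, then $(q,\rho,\La)$ is a
$C^1$ function of $t$ with values in $H^2(\Om)\times H^2(\Om)\times\R$.
\end{lemma}

The proof is given in Section \ref{sec:EL}, after the main computation. From now on,
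the notation of Section \ref{sec:rho} refers to the density $\rho$ in \eqref{EL}. Set
$$
\chi=\phi-4q,\qquad \cd=\av{|D^2\chi|^2}+8\av{|N|^2}.
$$
In terms of $\chi$, the first equation in \eqref{EL} becomes
\begin{equation}
\label{chi}
(1-\De)\chi=2(q-1)^2-\La-2 .
\end{equation}

\subsection{The main identity}

\begin{proposition}
\label{prop:1}
Let $\phi$ be a smooth periodic solution of \eqref{KS}. Then
\begin{equation}
\label{identity}
\La'(t)+\cd+\tfrac12\av{|\nabla\chi|^2}=12P .
\end{equation}
\end{proposition}

\begin{proof}
Differentiating the first equation in \eqref{EL} in time gives
$$
\De\phi_t-\phi_t=4(\De-q)q_t+\La'.
$$
We integrate against $\rho$. The term with $q_t$ vanishes because $(\De-q)\rho=0$, and
we obtain
\begin{equation}
\label{derivative}
\La'=\av{(q-1)\phi_t}
=-\av{(q-1)\De\phi}-\av{(q-1)\De^2\phi}-\tfrac12\av{(q-1)|\nabla\phi|^2}.
\end{equation}
We compute the three averages in turn.

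{\it The destabilizing term.} By \eqref{rule}, $\av{\De\phi}=\av{q\phi}$. So
\eqref{EL} and $\av q=0$ give
$$
\av{(q-1)\De\phi}=\av{q(\De\phi-\phi)}=4\av{q\De q}-2\av{q^3}.
$$
With $F=q^2$, \eqref{rule} says that $2\av{q\De q}+2P=\av{q^3}$. Therefore
\begin{equation}
\label{T1}
\av{(q-1)\De\phi}=-4P .
\end{equation}

{\it The fourth order term.} In the same way $\av{\De^2\phi}=\av{q\De\phi}$, and so
\begin{align*}
\av{(q-1)\De^2\phi}&=\av{q\De(\De\phi-\phi)}=\av{q\De(4\De q-2q^2)}\\
&=4\av{q\De^2q-q^2\De q}-4\av{q|\nabla q|^2}.
\end{align*}
Take $F=q\De q-|\nabla q|^2$. The third derivatives cancel in $\De F$, and by
\eqref{twod},
$$
\De F=q\De^2q+(\De q)^2-2|D^2q|^2=q\De^2q-2|N|^2 .
$$
Thus $\av{\De F}=\av{qF}$ means that
$\av{q\De^2q-q^2\De q}=2\av{|N|^2}-\av{q|\nabla q|^2}$. We arrive at
\begin{equation}
\label{T2}
\av{(q-1)\De^2\phi}=8\av{|N|^2}-8\av{q|\nabla q|^2}.
\end{equation}

{\it The nonlinear term.} By \eqref{chi},
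$\nabla\De\chi=\nabla\chi-4(q-1)\nabla q$. Hence \eqref{rule} and Bochner's formula
give
$$
\tfrac12\av{q|\nabla\chi|^2}=\tfrac12\av{\De|\nabla\chi|^2}
=\av{|D^2\chi|^2}+\av{|\nabla\chi|^2}-4\av{(q-1)\nabla q\cdot\nabla\chi}.
$$
On the other hand,
$\f12|\nabla\phi|^2=\f12|\nabla\chi|^2+4\nabla q\cdot\nabla\chi+8|\nabla q|^2$. When we
multiply by $q-1$ and average, the mixed terms cancel, and we get
\begin{equation}
\label{T3}
\tfrac12\av{(q-1)|\nabla\phi|^2}
=\av{|D^2\chi|^2}+\tfrac12\av{|\nabla\chi|^2}+8\av{q|\nabla q|^2}-8P .
\end{equation}

Now insert \eqref{T1}, \eqref{T2} and \eqref{T3} in \eqref{derivative}. The two terms
$\av{q|\nabla q|^2}$ cancel, and the result is \eqref{identity}.
\end{proof}

{\bf Remark:} The identity \eqref{twod} is the essential use of the dimension. In
three or more dimensions its left-hand side has no sign, and so neither does the
corresponding term in \eqref{T2}.

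\subsection{Control of the lower order term}

\begin{proposition}
\label{prop:2}
For every smooth periodic $\phi$,
\begin{equation}
\label{PI}
P\le C(1+\cd^{3/4}),\qquad I\le C(1+\cd^{1/2}).
\end{equation}
Consequently, every smooth periodic solution of \eqref{KS} satisfies
\begin{equation}
\label{growth}
\La'(t)+\tfrac12\cd\le C .
\end{equation}
\end{proposition}

\begin{proof}
The derivation of \eqref{T1} used only \eqref{EL}. Substituting
$\De\phi=\De\chi+4\De q$ in \eqref{T1}, we find
$$
4P=\av{(1-q)\De\chi}+4I-4\av{q\De q}.
$$
We have $\|1-q\|_\rho^2=1+I$, $\|\De\chi\|_\rho^2\le2\cd$ and $\|N\|_\rho^2\le\cd/8$.
So the second inequality in \eqref{W2} yields
$$
P\le4\sqrt{(1+I)\cd}+I .
$$
By the first inequality in \eqref{W2}, $I\le(2P)^{2/3}$. Hence
$$
P\le C\big(\cd^{1/2}+P^{1/3}\cd^{1/2}+P^{2/3}\big).
$$
Young's inequality gives the bound for $P$, and the bound for $I$ follows from it.
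Finally, $12P\le\f12\cd+C$, and \eqref{identity} implies \eqref{growth}.
\end{proof}

\subsection{Proof of Lemma \ref{le:EL}}
\label{sec:EL}

In this subsection only, bounds may depend on $\Om$ and $\phi$. Put $f=\De\phi-\phi$
and consider the map
$$
\mathcal F(q,\rho,\La)=\Big(4\De q-2q^2+\La,\ \De\rho-q\rho,\ \int_\Om\rho\,dx\Big)
$$
from $H^2\times H^2\times\R$ to $L^2\times L^2\times\R$, where all functions are
periodic. It is smooth, because $H^2\subset C^0$. We solve
$\mathcal F=(\tau f,0,1)$, $\rho>0$, by continuity in $\tau\in[0,1]$. All such
solutions are smooth by elliptic regularity. For $\tau=0$ there is the solution
$(0,|\Om|^{-1},0)$.

{\it Openness.} At a solution put $\cl=\De-q$. Then $\cl\rho=0$ and
$$
-\int_\Om\psi\,\cl\psi\,dx=\int_\Om\rho^2|\nabla(\psi/\rho)|^2\,dx ,
$$
so the kernel of $\cl$ is spanned by $\rho$. The derivative of $\mathcal F$ is
$$
(\dot q,\dot\rho,\dot\La)\mapsto
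\Big(4\cl\dot q+\dot\La,\ \cl\dot\rho-\rho\dot q,\ \int_\Om\dot\rho\,dx\Big).
$$
It is a compact perturbation of the isomorphism
$(4(\De-1)\dot q,(\De-1)\dot\rho,\dot\La)$, so it is Fredholm of index zero. Suppose
that $(\dot q,\dot\rho,\dot\La)$ is in its kernel. Integrating the first component
against $\rho$ gives $\dot\La=0$, whence $\dot q=a\rho$ for a constant $a$.
Integrating the second component against $\rho$ gives $a\int\rho^3=0$, so $\dot q=0$.
Then $\dot\rho$ is a multiple of $\rho$ with integral zero, so $\dot\rho=0$. The
derivative is therefore invertible. As positivity of $\rho$ is an open condition in
$H^2$, the set of $\tau$ for which a solution exists is open.

{\it Closedness.} Integrating the first equation against $\rho$ and against $1$ gives
$$
\La=\tau\av f-2\av{q^2},\qquad 2\int_\Om q^2\,dx=\int_\Om(\La-\tau f)\,dx .
$$
Thus $|\La|\le\|f\|_{L^\infty}$ and $q$ is bounded in $L^2$, uniformly in $\tau$. So
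$(1-\De)q$ is bounded in $L^1$, and $q$ is bounded in $L^4$ by \eqref{Gmap}. The
equation then bounds $q$ in $H^2$, and hence in $L^\infty$. Next,
$(1-\De)\rho=(1-q)\rho$ is bounded in $L^1$, so $\rho$ is bounded in $L^2$ and then in
$H^2$. If $\tau_n\to\tau$, a subsequence of the corresponding solutions converges
weakly in $H^2$ and uniformly. The limit is a solution with $\rho\ge0$ and
$\int\rho=1$, and $\rho>0$ by the strong maximum principle. This proves existence for
$\tau=1$.

{\it Uniqueness and the formula \eqref{Lambda}.} Let $(q,\rho,\La)$ solve \eqref{EL}.
Let $\tilde\rho$ be any competitor in \eqref{Lambda}, and put
$\tilde q=\De\tilde\rho/\tilde\rho$. Then
\begin{align*}
\int_\Om f\tilde\rho\,dx-2\int_\Om\tilde q^2\tilde\rho\,dx
&=\La+\int_\Om(4q\tilde q-2q^2-2\tilde q^2)\tilde\rho\,dx\\
&=\La-2\int_\Om(q-\tilde q)^2\tilde\rho\,dx .
\end{align*}
So $\La$ is the maximum in \eqref{Lambda}, and it is attained at $\rho$. Any other
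maximizer has $\tilde q=q$, so it lies in the kernel of $\cl$ and equals $\rho$. This
proves uniqueness. The $C^1$ dependence on $t$ now follows from the inverse function
theorem, since $t\mapsto f(t)$ is $C^1$ with values in $L^2$. \qed

\section{Global regularity and the bound on the energy density}

In this section we prove Theorem \ref{theo:1} and Corollary \ref{cor:1}. We compare
$\La$ with the local average
$$
U=\nu*\phi .
$$
The equation bounds $U$ from above, while $\La$ bounds it from below.

\subsection{Estimates of the local averages}

Let $\phi$ be a smooth periodic solution. Since $|D^k\nu|\le C_k\nu$,
$$
|\nu*(\De^2\phi+\De\phi)|=\Big|\sum_{j=1}^2\p_j(\De\nu+\nu)*\p_j\phi\Big|
\le C\nu*|\nabla\phi|\le\tfrac14\nu*|\nabla\phi|^2+C .
$$
Convolving \eqref{KS} with $\nu$, we obtain
\begin{equation}
\label{U}
U_t+\tfrac14\nu*|\nabla\phi|^2\le C .
\end{equation}

\begin{lemma}
\label{le:compare}
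For every smooth periodic $\phi$,
\begin{align}
\label{C1}
&-C\le\La+\min U\le C(1+\cd^{1/2}),\\
\label{C2}
&\|\phi+\La\|_{\Lul2}\le C\big(1+(\La+\max U)_+\big).
\end{align}
\end{lemma}

\begin{proof}
Put $v=q-1$ and $h=G*v^2\ge0$. By \eqref{chi},
\begin{equation}
\label{rep}
\chi+\La+2=2h,\qquad\text{that is,}\qquad \phi+\La=2h+4v+2 .
\end{equation}
Convolving with $\nu$ gives $U+\La=2(\nu*G)*v^2+4\nu*v+2$. We apply \eqref{kernels},
which also implies $\nu\le CG$, and the inequality
$4|v|\le\varepsilon v^2+4/\varepsilon$. This yields the pointwise bounds
\begin{equation}
\label{twosided}
c\,\nu*v^2-C\le U+\La\le C(1+h).
\end{equation}

The left inequality proves the lower bound in \eqref{C1}. Together with \eqref{Gmap},
it also gives
$$
\|v^2\|_{\Lul1}\le C\big(1+(\La+\max U)_+\big).
$$
By \eqref{rep} and \eqref{Gmap},
$\|\phi+\La\|_{\Lul2}\le C(1+\|v^2\|_{\Lul1})$, and \eqref{C2} follows.

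The right inequality in \eqref{twosided}, at a minimum point of $h$, gives
$\La+\min U\le C(1+\av h)$. Averaging \eqref{rep} and \eqref{chi}, we get
$$
2\av h=\av\chi+\La+2=\av{\De\chi}+2\av{(q-1)^2}\le\sqrt{2\cd}+2I+2 .
$$
The upper bound in \eqref{C1} now follows from \eqref{PI}.
\end{proof}

\subsection{The periodic case}

Let $\phi_0$ be periodic, $M=1+\|\phi_0\|_{\Lul2}$ and $t_0=cM^{-4}$, as in Lemma
\ref{le:local}. Let $[0,T^*)$ be the maximal interval of existence. On $[0,t_0]$ the
estimate \eqref{main} follows from $\|\phi\|_{X_{t_0}}\le CM$. By \eqref{smoothing},
$$
\|\phi(t_0)\|_{L^\infty}+\|\De\phi(t_0)\|_{L^\infty}\le CM^4 .
$$
Thus $\La(t_0)$ and $\max U(t_0)$ are at most $CM^4$. Integrating \eqref{growth} and
\eqref{U}, we find that for $t_0\le t<T^*$,
$$
\La(t)\le C(M^4+t),\qquad \max U(t)\le C(M^4+t).
$$
The lower bound in \eqref{C1} turns each of these into a lower bound for the other
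quantity. Hence
$$
|\La(t)|+\|U(t)\|_{L^\infty}\le C(M^4+t).
$$
By \eqref{C2}, $\|\phi(t)\|_{\Lul2}\le C(M^4+t)$. In view of Lemma \ref{le:local},
this proves that $T^*=\infty$. Integrating \eqref{U} once more, we get
$$
\int_{t_0}^t(\nu*|\nabla\phi|^2)(s,x)\,ds\le4U(t_0,x)-4U(t,x)+Ct\le C(M^4+t).
$$
Since $\nu\ge c$ on $-Q$, this completes the proof of \eqref{main}. The remaining
assertions of Theorem \ref{theo:1} for periodic data follow by applying Lemma
\ref{le:local} repeatedly.

For a periodic function $F$, the mean over $x\in\Om$ of $\int_{x+Q}F$ equals the mean
of $F$. So Corollary \ref{cor:1} follows from \eqref{main} after division by $t$.

\subsection{The whole plane}

Let $\phi_0\in\Lul2$. For an integer $n\geq1$, let $\phi_{0,n}$ be the periodic
extension of the restriction of $\phi_0$ to $[-n,n)^2$. Then
$\|\phi_{0,n}\|_{\Lul2}\le2\|\phi_0\|_{\Lul2}$. The corresponding periodic solutions
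$\phi_n$ are global and satisfy \eqref{main} uniformly in $n$.

By Lemma \ref{le:local}, the $\phi_n$ are bounded in $X_T$ for every $T$, and all
their derivatives are bounded on $[\delta,T]\times\R^2$, uniformly in $n$. A
subsequence therefore converges, with all derivatives, locally uniformly on
$(0,\infty)\times\R^2$. The limit $\phi$ satisfies the same bounds, including
\eqref{main}.

It remains to pass to the limit in \eqref{duhamel} at a fixed point $(t,x)$. We have
$S(t)\phi_{0,n}(x)\to S(t)\phi_0(x)$, because the data agree on $[-n,n)^2$ and the
kernel decays rapidly. The integrands converge for each $s\in(0,t)$, and by
\eqref{semigroup} they are dominated by a fixed multiple of $(t-s)^{-1/4}s^{-3/4}$.
Thus $\phi$ is a global solution. Uniqueness, and continuity in $L^2(\R^2)$ when
$\phi_0\in L^2(\R^2)$, follow from Lemma \ref{le:local}. Theorem \ref{theo:1} is
proved.

\section{Estimates of the absorbing ball and of the higher norms}

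So far we have used only the consequence $\La'\le C$ of \eqref{growth}. The
dissipation $\cd$ now lets us remove the dependence on the data.

\subsection{Proof of Theorem \ref{theo:2}}

Let $y(t)=\La(t)+\min U(t)$. This function is locally Lipschitz for $t>0$. By
\eqref{U}, the derivative of $\min U$ is at most $C$ almost everywhere. By \eqref{C1},
$y_+^2\le C(1+\cd)$. So \eqref{growth} implies that
$$
y'\le C_1-c_1y_+^2\qquad\text{for almost every } t>0,
$$
with absolute constants $C_1,c_1>0$. We compare $y$ with the supersolution
$\sqrt{C_1/c_1}+1/(c_1(t-\varepsilon))$ on $(\varepsilon,\infty)$, and let
$\varepsilon\to0$. This gives
\begin{equation}
\label{y}
\La(t)+\min U(t)\le C(1+t^{-1}),\qquad t>0 .
\end{equation}

To use \eqref{C2}, we must replace the minimum by the maximum. By Jensen's inequality
and \eqref{U}, $U_t+\f14|\nabla U|^2\le C$. Along any path $x(t)$, therefore,
$$
\f d{dt}U(t,x(t))\le C-\tfrac14|\nabla U|^2+|x'||\nabla U|\le C+|x'|^2 .
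$$
Fix $0<s<t$. By periodicity, every point of $\R^2$ is within distance $\sqrt2L$ of a
minimum point of $U(t-s,\cdot)$. Joining the two by a straight path gives
$$
\max U(t)\le\min U(t-s)+\f{2L^2}s+Cs .
$$
Also, $\La(t)\le\La(t-s)+Cs$ by \eqref{growth}. Take $s=\min(t/2,L)$ and use \eqref{y}
at time $t-s$. Since $L\ge1$, we obtain
$$
\La(t)+\max U(t)\le C\Big(L+\f{L^2}t\Big).
$$
By \eqref{C2}, $\|\phi(t)+\La(t)\|_{\Lul2}$ satisfies the same bound. Averaging over
the translates of $Q$ shows that, for periodic $F$,
$$
|\bar F|\le|\Om|^{-1/2}\|F\|_{L^2(\Om)}\le\|F\|_{\Lul2}.
$$
With $F=\phi+\La$ this proves \eqref{absorb}. With $F=\phi-\bar\phi$ it proves the last
assertion of the theorem. \qed

\subsection{Proof of Corollary \ref{cor:2}}

By Theorem \ref{theo:2}, there is $M=CL\geq1$ such that
$\|\phi(t)-\bar\phi(t)\|_{\Lul2}\le M$ for $t\ge L$. Put $T=cM^{-4}$, and let
$t\ge2L$. Adding a constant to a solution gives a solution. So we may apply Lemma
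\ref{le:local} to $\phi-\bar\phi(t-T)$ on $[t-T,t]$. Then \eqref{smoothing} gives
$$
\|D^k\phi(t)\|_{L^\infty}\le C_kMT^{-(k+1)/4}\le C_kL^{k+2},
$$
which is \eqref{higher}.

For the same reason, the maps $\Sigma(t)\phi_0=\phi(t)-\bar\phi(t)$ form a semigroup on
the mean zero functions in $L^2(\Om)$. They are continuous by Lemma \ref{le:local} and
\eqref{main}. By \eqref{higher}, a closed ball of $H^1(\Om)$, which is compact in
$L^2(\Om)$, absorbs all trajectories by time $2L$. A semigroup of continuous maps with
a compact absorbing set has a compact global attractor $\mathcal A$, and
$\Sigma(t)\mathcal A=\mathcal A$ for all $t$ \cite[Chapter I, Theorem 1.1]{Temam}.

The elements of $\mathcal A$ have $\Lul2$ norm at most $M$. By the Lipschitz estimate
in Lemma \ref{le:local}, there is $C_\Om$ such that
$$
\|\Sigma(T)\phi_0-\Sigma(T)\psi_0\|_{H^1(\Om)}\le C_\Om\|\phi_0-\psi_0\|_{L^2(\Om)},
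\qquad\phi_0,\psi_0\in\mathcal A .
$$
The $H^1$ ball of radius $C_\Om$ can be covered by finitely many, say $m$, balls of
radius $1/4$ in $L^2$. Since $\mathcal A=\Sigma(T)\mathcal A$, a cover of $\mathcal A$
by $n$ balls of radius $r$ with centers in $\mathcal A$ yields a cover by at most $mn$
such balls of radius $r/2$. Hence the fractal dimension of $\mathcal A$ is at most
$\log_2m$. \qed

\end{document}
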